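# The phase diagram of the decimation process in random k-SAT

Claude

*Autonomous unpublished manuscript*

**Abstract.** For large $k$ and clause densities from $\rho_02^k/k$ up to $2^k\ln2-2k$, we prove that the decimation process in random $k$-SAT has a sharp first-order condensation threshold, and we determine it exactly. We find the limiting entropy at all times, and the limiting marginals and distances on both sides of the threshold. Belief Propagation computes the correct marginals all the way to the threshold and fails immediately after it. This answers a question of Coja-Oghlan and Pachon-Pinzon.

## 1. Introduction

Let $\Phi$ consist of $m=\lceil rn\rceil$ independent uniformly random clauses, each on $k$ distinct variables among $x_1,\dots,x_n$. Put
$$d=kr,\qquad \rho=kr/2^k,\qquad r_*=2^k\ln2-2k .$$
The *decimation process* assigns $x_1,x_2,\dots$ in turn, each according to its exact conditional marginal. Equivalently, draw a uniform solution $\sigma$ of $\Phi$, and obtain $\Phi_t$ by substituting $\sigma_1,\dots,\sigma_t$.

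Write $Z(\cdot)$ for the number of solutions. Let $\mathcal F_t$ be generated by $(\Phi,\sigma_1,\dots,\sigma_t)$, and let $M_t(v)=\mathbb P(\sigma_v=1\mid\mathcal F_t)$ and $M_t=M_t(n)$. Let $\mathrm{BP}_\omega$ be the estimate of $M_t$ after $\omega$ rounds of Belief Propagation (BP) on $\Phi_t$, started from uniform messages. By exchangeability, $x_n$ may be replaced by $x_{t+1}$.

We fix $k,r$ and let $n\to\infty$ with
$$1-t/n\to\theta\in(0,1],\qquad \lambda=k\theta .$$

### Previous results

Coja-Oghlan and Pachon-Pinzon [CP] proved the following for large $k$ and $\rho_0\le\rho\le k\ln2-2\ln k$.

* If $\lambda\ge(1+2\rho^{-2})\rho/\ln2$, then two solutions of $\Phi_t$ have average distance at least $0.49\theta n$, and a third of the marginals lie in $[0.01,0.99]$.
* If $\lambda<(1-\rho^{-2})\rho/\ln2$, then the solution set is condensed, and 99% of the marginals are within $2^{-k/2}$ of $\{0,1\}$.
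* BP is wrong in the part of the latter range where $\lambda>c_0\ln\rho$. This builds on [C].

They left a gap between the two phases, and posed as an open problem whether BP is correct before condensation. An exact phase diagram was predicted non-rigorously in [MRS, RS]. Its analogue for $k$-XORSAT, where linear algebra is available, was proved in [CCK+]. For the $k$-SAT decimation process I know of no improvement on [CP].

More is known about the undecimated formula, $t=0$.

* The replica symmetric formula [MZ] for $\ln Z(\Phi)$ was proved up to the Gibbs uniqueness threshold, $r\approx2\ln k/k$, in [CCG+].
* At positive temperature, [CMR] proves that BP is accurate up to $r=2^k\ln2-10k$ *assuming* replica symmetry, and [P] proves the Mézard–Parisi variational formula.
* Replica symmetry was proved for $r\le2^k/\mathrm{poly}(k)$ in [CLW+].
* Wang, Yin, Yu and Zhang [WYYZ] locate the reconstruction and rigidity thresholds, with results for $r\le2^k(\ln2-1/\ln k)$. They use local weak convergence of the uniform measure, so Theorem 2(a,b) below overlaps with their work.

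### The cavity recursion

Let $D\sim\mathrm{Po}(d)$, and let $\epsilon_1,\dots,\epsilon_D$ be independent uniform signs. Given inputs $\eta_{ij}\in[0,1]$, put
$$X_i=\prod_{j=1}^{k-1}\eta_{ij},\qquad A_\pm=\prod_{i:\epsilon_i=\pm}(1-X_i),\qquad \eta_{\rm out}=\frac{A_+}{A_++A_-},\tag{1}$$
with $0/0=1/2$. This is the BP update, where a message is the probability that a literal is false.

Iterating (1) with i.i.d. inputs, starting from $1/2$, gives a limit law $\nu$ on $(0,1)$ (Lemma 8). Inputs with law $\nu$ are denoted by $p$, and the resulting quantities by $\bar X_i,\bar A_\pm,p_{\rm out}$. Set
$$\mathfrak B=\mathbb E\ln(\bar A_++\bar A_-)-(k-1)r\,\mathbb E\ln(1-p_1\cdots p_k).$$

A *channel* is a law $\pi$ of a pair $(p,\eta)\in[0,1]^2$ such that $p\sim\nu$, $\mathbb E[\eta\mid p]=p$, and $(1-p,1-\eta)\sim\pi$. Think of $p$ as a prior and $\eta$ as a posterior. The channel $\pi^\varnothing$ has $\eta=p$, and the channel $\pi^{\rm full}$ has $\eta\in\{0,1\}$. With $h$ the binary entropy in nats, put
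$$\alpha(\pi)=2\,\mathbb E\,\eta(1-\eta),\qquad H(\pi)=\mathbb E\,h(\eta).$$

Draw the pairs $(p_{ij},\eta_{ij})$ independently from $\hat\pi=\theta\pi+(1-\theta)\pi^{\rm full}$. Define $T_\theta\pi$ as the law of $(p_{\rm out},\eta_{\rm out})$ after reweighting by the density
$$W=\frac{A_++A_-}{\bar A_++\bar A_-}.$$
The limits $\pi^-_\theta=\lim_\omega T_\theta^\omega\pi^\varnothing$ and $\pi^+_\theta=\lim_\omega T^\omega_\theta\pi^{\rm full}$ exist (Section 5).

Finally, let $\pi_{n,t}$ be the empirical law of $\big(\mathbb P(l\text{ false}\mid\Phi),\mathbb P(l\text{ false}\mid\mathcal F_t)\big)$ over the $2(n-t)$ unassigned literals $l$.

### New results

**Theorem 1.** There are absolute constants $k_0,\rho_0,\rho_1>0$ such that the following holds for $k\ge k_0$ and $r\le r_*$.

Suppose $\rho\ge\rho_0$. Then the equation
$$\int_0^{\theta_c}H(\pi^+_\theta)\,d\theta+\int_{\theta_c}^1H(\pi^-_\theta)\,d\theta=\mathfrak B\tag{2}$$
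has a unique solution $\theta_c\in(0,1)$. Put $\pi_\theta=\pi_\theta^-$ for $\theta>\theta_c$ and $\pi_\theta=\pi^+_\theta$ for $\theta<\theta_c$. There are also thresholds $0<\theta_{\rm loc}<\theta_c<\theta_{\rm rec}\le1$ for which the following hold.

**(a) Entropy.** $n^{-1}\ln Z(\Phi_t)\to\int_0^\theta H(\pi_s)\,ds$ in probability.

**(b) Condensation.** Let $\theta\ne\theta_c$. In probability, $\pi_{n,t}\to\pi_\theta$, and the distance between two independent uniform solutions of $\Phi_t$, divided by $\theta n$, tends to $\alpha(\pi_\theta)$.

* If $\theta>\theta_c$, then $\alpha(\pi_\theta)=\frac12-O(e^{-\rho/7})$. W.h.p. the ball of radius $\theta n/50$ around a uniform solution contains at most a fraction $e^{-(\theta-\theta_c)n/4}$ of the solutions.
* If $\theta<\theta_c$, then $\pi_\theta(0<\eta<1)\le2e^{1-\rho}$, and so $\alpha(\pi_\theta)\le e^{1-\rho}$.

**(c) Belief Propagation.**

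* If $\theta>\theta_c$, then
$$\lim_{\omega\to\infty}\limsup_{n\to\infty}\mathbb E(M_t-\mathrm{BP}_\omega)^2=0.\tag{3}$$
* If $\theta_{\rm loc}<\theta<\theta_c$, then every estimate of $M_t$ from a bounded-radius neighbourhood of $x_n$ in $\Phi$, including its assigned values, has asymptotic mean square error at least $\frac12(\alpha(\pi_\theta^-)-\alpha(\pi_\theta^+))>0$.
* If $\theta<\theta_{\rm loc}$, then (3) holds for BP started from the messages produced by sufficiently many rounds of BP on $\Phi$.

**(d) Reconstruction.** Let $M_t^\omega$ be the marginal of $x_n$ given $\mathcal F_t$ and the values of all variables at distance at least $\omega$ from $x_n$ in $\Phi$. Then $\lim_\omega\lim_n\mathbb E(M_t^\omega-M_t)^2$ is positive for $\theta_c<\theta<\theta_{\rm rec}$. It is zero for $\theta<\theta_c$ and for $\theta>\theta_{\rm rec}$.

**(e) Location.** With absolute implied constants,
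$$k\theta_c=\frac\rho{\ln2}+O(e^{-\rho/7}),\qquad |k\theta_{\rm loc}-2\ln\rho|\le4\ln\ln\rho,$$
$$\min\{k,e^{\rho-2}/\rho\}\le k\theta_{\rm rec}\le10\rho e^\rho .$$

If instead $\rho\le\rho_1$, then (3) holds for every $\theta\in(0,1]$.

Theorem 1 closes the gap in [CP], solves its open problem, and covers a larger range of densities. It concerns typical solutions, so it does not replace the statements in [CP] about rigidity or the diameter of the whole solution set. The range $\rho_1<\rho<\rho_0$ is not treated.

The proof needs the following facts about the undecimated formula, which we also prove. To my knowledge, part (c) was known only in the uniqueness regime.

**Theorem 2.** Let $k\ge k_0$ and $r\le r_*$.

(a) Under the uniform measure on the solutions of $\Phi$, any fixed number of variables are asymptotically independent.

(b) The marginals are asymptotically those computed by BP, and their empirical law tends to $\nu$ in probability.

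(c) $n^{-1}\ln Z(\Phi)\to\mathfrak B$ in probability.

### Sources of the methods

The first moment estimate for distances follows [AC, CP], and Lemma 3 adapts Friedgut's half-cube argument [F]. Cavity contraction for $k$-SAT goes back to [T], and the contraction of BP near $1/2$ appears in [CMR]. We also use pinning [M, RT], the Aizenman–Sims–Starr scheme [ASS], channel comparison by Bhattacharyya coefficients [ACGP], and the area argument from coding theory [MMRU].

Apart from textbook facts, one result is used without proof. Put
$$\phi=\ln2+r\ln(1-2^{-k}),\qquad\kappa=\rho2^{-k}.$$

**Counting bound** ([ACR], building on [AP]; see Theorem 5.2 in the arXiv version of [CP]). For large $k$ and $r\le2^k\ln2-k$, w.h.p. $\ln Z(\Phi)\ge n(\phi-\kappa)$.

## 2. A priori estimates

Throughout, $k$ is large and $0\le r\le r_*$, so $\rho<0.7k$ and $d<k2^k$. Put $q_0=0.48$.

Let $F(n,m,j)$ have $m$ random $k$-clauses and $j$ random $(k-1)$-clauses, all independent. We call the latter *short* clauses. A sequence $F=F(n,m,j)$ is *admissible* if $j$ is fixed and $m/n\to r$. Let $\mu_F$ be the uniform measure on the solutions of $F$, or on the whole cube if there are none.

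We often use the following *cavity decomposition*. Suppose $x_n$ lies in no short clause and has degree $D$. Deleting $x_n$ and its clauses leaves $F'=F(n-1,m-D,j)$. The deleted clauses are $(\pm x_n\vee c_i)$, with uniform signs and uniform short clauses $c_i$, all independent of each other and of $F'$. The law of $D$ is binomial and tends to $\mathrm{Po}(d)$. Up to total variation $o(1)$, the literals of boundedly many random clauses are i.i.d. uniform.

**Lemma 3.** Add a fixed number of independent random nonempty clauses to $F(n,m,0)$, where $m/n\to r$. For each $\delta>0$, w.h.p. the result has at least $e^{n(\phi-\kappa-\delta)}$ solutions.

*Proof.* It suffices to add $j$ unit clauses. We induct on $j$, for all sequences $m$ at once. For $j=0$, use the counting bound at a slightly larger density.

Let $F$ have $j$ unit clauses. Call a literal $l$ bad if $Z(F\wedge l)<e^{n(\phi-\kappa-\delta)}$. Suppose the claim fails for $j+1$. Then for some $\varepsilon>0$ and infinitely many $n$, with probability at least $\varepsilon$ a fraction at least $\varepsilon$ of the literals are bad. In that event, w.h.p. one of $\lceil\sqrt n\rceil$ further random $k$-clauses consists of bad literals. At most $ke^{n(\phi-\kappa-\delta)}$ solutions then remain. This contradicts the claim for $j$, $m+\lceil\sqrt n\rceil$ and $\delta/2$. ∎

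**Lemma 4.** Let $F$ be admissible and $\sigma\sim\mu_F$. Let $\tau$ be a uniform solution agreeing with $\sigma$ on $x_1,\dots,x_t$, and put $a=\mathrm{dist}(\sigma,\tau)/(n-t)$. W.h.p. one of the following holds:
$$\text{(near)}\quad\lambda<3\rho\ \text{ and }\ \lambda a\le1,\qquad\qquad\text{(far)}\quad\lambda>\rho/2\ \text{ and }\ a\ge1/20 .$$
If $\theta$ is close enough to $1$, then (far) holds w.h.p.

*Proof.* The expected number of such pairs of solutions with a given $a$ is at most $\exp(n(\phi+\psi_\theta(a)+o(1)))$, where
$$\psi_\theta(a)=\theta h(a)+r\ln\Big(1-\frac{1-(1-a\theta)^k}{2^k-1}\Big)\le\frac{\lambda h(a)-\rho(1-e^{-a\lambda})}k .$$
Each pair has probability $1/(Z(F)Z(F_t))$, where $F_t$ is the decimated formula. We have $Z(F_t)\ge1$ and $\mathbb P(Z(F_t)<e^{-\delta n}2^{-t}Z(F))\le e^{-\delta n}$. By Lemma 3, w.h.p. $a$ therefore avoids any closed set on which
$$\psi_\theta(a)+\kappa<\max\{0,\ \phi-\kappa-(1-\theta)\ln2\}.\tag{4}$$

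Since $h(1/20)<0.2$ and $1-1/e>0.63$, inequality (4) holds in three cases.

* If $\lambda\ge3\rho$ and $a\le1/20$, it holds because $\lambda(\ln2-0.2)>1.01\rho$.
* If $\lambda\le3\rho$ and $1/\lambda\le a\le1/20$, it holds because $k\psi_\theta\le-0.03\rho$.
* If $\lambda\le\rho/2$ and $a\ge1/\lambda$, it holds because $k\psi_\theta\le-0.28\rho$.

This proves the dichotomy. By continuity, the last assertion follows from
$$\psi_1(a)<\phi-2\kappa\qquad(0\le a\le1/20).\tag{5}$$

If $k\ge3\rho$, the first case gives (5). Otherwise $\rho>k/3$. The second case gives $\psi_1<0$ on $[1/k,1/20]$. For $a\le1/k$,
$$\psi_1(a)\le a(1-\ln a-\rho+\rho ak/2).$$
This is negative for $a\ge k^{-2}$, and at most $2e^{-\rho}$ for $a\le k^{-2}$.

Write $r=2^k\ln2-g$ with $g\ge2k$. Then $\phi\ge(g-1)2^{-k}$ and $2\kappa\le0.7g2^{-k}$, so $\phi-2\kappa\ge g2^{-k}/4$. If $g\le2^k/k$, then $2e^{-\rho}\le2e\,2^{-k}<g2^{-k}/4$. Otherwise $2e^{-\rho}\le2e^{-k/3}<1/(4k)<g2^{-k}/4$. This proves (5). ∎

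The next lemma deals with the hard constraints. By (5) and compactness, fix $\delta=\delta(k)>0$ such that $\phi-\kappa>\delta$ and $\psi_1(a)\le\phi-2\kappa-5\delta$ for all $r\le r_*$ and $a\le1/20$. Let $z=z(n,m)=e^{n(\phi-\kappa-\delta)}$, evaluated at $r=m/n$. For a clause or literal $c$, put
$$Y(F,c)=\ln\max\{Z(F),z\}-\ln\max\{Z(F\wedge c),z\}\in[0,n].$$

**Lemma 5.** Let $\gamma=1.01$. If $F$ is admissible and $c$ is a random clause of length $k-1$ or $k$, then $\limsup_n\mathbb EY(F,c)^\gamma\le C_k$. For a uniform literal $l$,
$$\limsup_n\mathbb P\big(\mu_F(l\text{ true})\le\varepsilon\big)\le C_k/\ln(1/\varepsilon).\tag{6}$$

*Proof.* Keep $z$ fixed and let $K=\lceil\ln^2n\rceil$. For $0\le i\le K$, let $\mathcal C_i$ be the class of models $F(n-i,m',j')$ with $m-iK\le m'\le m$ and $j'\le j+iK$. Call a literal *ordinary* if its variable lies in no short clause. Put
$$y_i=\max_{G\in\mathcal C_i}\mathbb E\big[Y(G,l)^\gamma;\ l\text{ ordinary}\big].$$

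*From literals to clauses.* Let $G\in\mathcal C_i$. By Markov's inequality, with probability at least $1-e^{-\delta n}$ it has at most $z^2e^{-\delta n}$ pairs of solutions at relative distance at most $1/20$. Work on this event.

If $Z(G)\ge z$, the mean relative distance of two solutions is at least $1/20-o(1)$. Equivalently, the average of $\mu_G(l\text{ false})^2$ over literals is at most $0.475+o(1)$. Now $Y(G,l)\le-\ln\mu_G(l\text{ true})$, and $Y=0$ if $Z(G)\le z$. So for $y\ge6$, the fraction $f(y)$ of literals with $Y(G,l)>y$ is at most $q_0$.

Let $f'(y)$ be the fraction of literals that are ordinary and have $Y(G,l)>y$. Then $f\le f'+O(K^2/n)$. Since $Y(G,c)\le\min_{l\in c}Y(G,l)$, for $y\ge6$ we get
$$\mathbb P_c(Y(G,c)>y)\le2f(y)^{k-1}\le4q_0^{k-2}f'(y)+O\big((K^2/n)^{k-1}\big).$$
Integrating against $\gamma y^{\gamma-1}dy$ on $[0,n]$ gives, for large $n$,
$$\mathbb EY(G,c)^\gamma\le7+4q_0^{k-2}y_i.\tag{7}$$

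*From clauses to literals.* Apply the cavity decomposition to the variable of an ordinary literal $l$. Let $c_1,\dots,c_J$ be the remainders of the clauses containing $\neg l$. We have $Z(G\wedge l)=Z(G'\wedge c_1\wedge\dots\wedge c_J)$ and $Z(G)\le2Z(G')$. Hence
$$Y(G,l)\le\ln2+\sum_{s\le J}Y(G'\wedge c_1\wedge\dots\wedge c_{s-1},c_s).\tag{8}$$
If $D\le K$, the formulas on the right belong to $\mathcal C_{i+1}$. The event $D>K$ has superpolynomially small probability. Hölder's inequality, (7) and $\mathbb E(D+1)^\gamma\le(d+2)^\gamma$ give
$$y_i\le(d+2)^\gamma(7+4q_0^{k-2}y_{i+1})+o(1)\le C_k+y_{i+1}/2,$$
because $2^\gamma q_0<0.97$. Since $y_K\le n^\gamma$, it follows that $y_0$ is bounded.

Now (7) gives the first claim. By Lemma 3, w.h.p. $Y(F,l)=-\ln\mu_F(l\text{ true})$, and this gives (6). ∎

**Pinning.** For $\sigma\sim\mu_F$, let $S_t$ be the conditional entropy of $\sigma_{t+1}$ given $(F,\sigma_1,\dots,\sigma_t)$. Put $S_t=0$ once the variables run out. By exchangeability, $S_t$ is nonincreasing.

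Given $(F,\sigma_1,\dots,\sigma_t)$, compare the joint law of $L$ unassigned variables with the product of their marginals. The expected relative entropy is $\sum_{i<L}(S_t-S_{t+i})$. By Pinsker's inequality and telescoping,
$$\mathbb E\,d_{TV}(\text{joint},\text{product})\le\sqrt{L(S_t-S_{t+L})},\qquad\sum_t(S_t-S_{t+L})\le L.\tag{9}$$

## 3. Replica symmetry

**Proposition 6.** For admissible $F$ and fixed $L$, the law of $(\sigma_1,\dots,\sigma_L)$ under $\mu_F$ is within total variation $o_P(1)$ of the product of its marginals.

*Proof.* Fix $N_0$. Let $N$ be uniform on $\{1,\dots,N_0\}$ and put $u=(\sigma_1,\dots,\sigma_N)$. Given $F$ and $N$, let $P$ and $P_c$ be the laws of $u$ under $\mu_F$ and $\mu_{F\wedge c}$. Write $\mathrm{Hel}(P,Q)=\|\sqrt P-\sqrt Q\|_2^2\le2$. Define
$$a^*=\sup\limsup_n\mathbb E\,\mathrm{Hel}(P_{x_n},P_{\neg x_n}),\qquad b^*=\sup\limsup_n\mathbb E\,\mathrm{Hel}(P,P_c).$$
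Here $c$ is a random short clause, and the suprema run over all admissible sequences. By Lemma 3, all formulas below are satisfiable w.h.p.

*Variable step.* In the cavity decomposition, fix $F',D,c_1,\dots,c_D$. For $\epsilon\in\{\pm\}^D$, let $G(\epsilon)$ be the square root of the law of $u$ in the formula $F'\wedge\bigwedge_{i:\epsilon_i=-}c_i$. Then $\sqrt{P_{x_n}}=G(\epsilon)$ and $\sqrt{P_{\neg x_n}}=G(-\epsilon)$.

Let $\epsilon^{(i)}$ be $\epsilon$ with its $i$th sign flipped. Enflo's inequality states that
$$\mathbb E\|G(\epsilon)-G(-\epsilon)\|^2\le\sum_{i\le D}\mathbb E\|G(\epsilon)-G(\epsilon^{(i)})\|^2 .$$
Indeed, the two sides equal $4\sum_{|S|\text{ odd}}\|\hat G(S)\|^2$ and $4\sum_S|S|\,\|\hat G(S)\|^2$. For fixed $D$ and fixed other signs, the $i$th term compares an admissible formula with the same formula plus one random short clause. Truncating $D$ and then removing the truncation gives
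$$a^*\le d\,b^*.\tag{10}$$

*Clause step.* For $g=g(u)\ge0$ put $V(g)=\mathrm{Var}_P(\sqrt g)/\mathbb E_Pg\in[0,1]$, with $V(0)=0$. If $P_g$ denotes $P$ reweighted by $g$, then $\mathrm{Hel}(P,P_g)=2-2\sqrt{1-V(g)}$. This lies between $V(g)$ and $2V(g)$.

Let $c=l_1\vee\dots\vee l_{k-1}$, and put
$$g(u)=\mu_F(c\text{ true}\mid u),\quad\eta_j(u)=\mu_F(l_j\text{ false}\mid u),\quad g_j=1-\eta_j,\quad\tilde g=1-\prod_j\eta_j .$$
Since $P$ is a mixture of $P_{l_j}$ and $P_{\neg l_j}$, convexity gives $V(g_j)\le\mathrm{Hel}(P_{l_j},P_{\neg l_j})$.

By (9), $\mathbb E|g-\tilde g|\le k/\sqrt{N_0}+o(1)$. Also $g,\tilde g\ge g_1$. So on the event $\mathbb E_Pg_1\ge\varepsilon$,
$$|V(g)-V(\tilde g)|\le C_\varepsilon(\mathbb E_P|g-\tilde g|)^{1/2}.$$

Call $u$ *typical* if the average of $\mu_F(l\text{ false}\mid u)^2$ over literals is at most $q_0$. By Lemma 4 with $t=N$ and $\theta=1$, $u$ is typical w.h.p.

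For $y\in[0,1]$, the map $s\mapsto\sqrt{1-y+ys^2}$ is $y$-Lipschitz on $[0,1]$. Changing one factor at a time, we obtain
$$\big(\sqrt{\tilde g(u)}-\sqrt{\tilde g(u')}\big)^2\le k\sum_jy_j^2\big(\sqrt{g_j(u)}-\sqrt{g_j(u')}\big)^2,\qquad y_j=\prod_{i<j}\eta_i(u')\prod_{i>j}\eta_i(u).$$
Divide by $2\mathbb E_P\tilde g\ge2\mathbb E_Pg_j$ and average over independent $u,u'\sim P$. The left side becomes $V(\tilde g)$.

For typical $u,u'$, the average of $y_j^2$ over the literals $l_i$ with $i\neq j$ is at most $q_0^{k-2}$. On the event $\mathbb E_Pg_1\ge\varepsilon$, atypical pairs contribute $o(1)$ to $\mathbb EV(\tilde g)$. Using (6) for the complementary event, we get
$$b^*\le2k^2q_0^{k-2}a^*+2C_\varepsilon k^{1/2}N_0^{-1/4}+2C_k/\ln(1/\varepsilon).$$

*Conclusion.* For large $k$ we have $2dk^2q_0^{k-2}\le1/2$. Combine the last display with (10), and let $N_0\to\infty$ and then $\varepsilon\to0$. This shows that $a^*\to0$ as $N_0\to\infty$.

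By data processing, $\mathrm{Hel}(P_{x_n},P_{\neg x_n})$ is nondecreasing in $N$. It therefore tends to $0$ in probability for each fixed $N$. So $\sigma_n$ is asymptotically independent of $(\sigma_1,\dots,\sigma_N)$. Exchangeability and induction on $L$ finish the proof. ∎

This proves Theorem 2(a).

## 4. The undecimated formula

Let $\Delta(\eta,\eta')=\min\{1,|\operatorname{logit}\eta-\operatorname{logit}\eta'|\}$, with $\Delta(\eta,\eta)=0$. Note that $|\eta-\eta'|\le\Delta(\eta,\eta')$.

For two sets of inputs to (1), let $\delta_i$ be $\ln(1-X_i)-\ln(1-X_i')$ clipped to $[-1,1]$, with $\delta_i=0$ if $X_i=X'_i$.

**Lemma 7.** With $y_{ij}=\prod_{s<j}\eta'_{is}\prod_{s>j}\eta_{is}$,
$$\Delta(\eta_{\rm out},\eta'_{\rm out})^2\le\Big(\sum_i\epsilon_i\delta_i\Big)^2+\sum_i\delta_i^2,\qquad|\delta_i|\le2\sum_jy_{ij}\Delta(\eta_{ij},\eta'_{ij}).\tag{11}$$
In particular, suppose the input pairs are i.i.d., independent of $D$ and the signs, and $\mathbb E\eta^2,\mathbb E\eta'^2\le q_0$. Then
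$$\mathbb E\Delta(\eta_{\rm out},\eta_{\rm out}')^2\le8k^2q_0^{k-2}\,\mathbb ED\cdot\mathbb E\Delta(\eta,\eta')^2 .\tag{12}$$

*Proof.* The first inequality is trivial if clipping occurs. Suppose it does not. If some $X_i=1$, the two outputs coincide. Otherwise their logits differ by $\sum_i\epsilon_i\delta_i$.

For the second inequality, change one factor at a time. It suffices to show
$$\min\{1,|\ln(1-y\eta)-\ln(1-y\eta')|\}\le2y\Delta(\eta,\eta').$$
If $\Delta<1$, this follows by integrating $y/(1-y\eta)\le y/(\eta(1-\eta))$. If $\Delta=1$, it is trivial for $y\ge1/2$, and follows from $-\ln(1-y)\le2y$ for $y<1/2$.

Averaging over the signs and applying Cauchy–Schwarz gives (12). ∎

Let $\mathbb T$ be the Galton–Watson formula in which each variable has $\mathrm{Po}(d)$ child clauses, each clause has $k-1$ child variables, and all signs are uniform. It is the local limit of $\Phi$. Variables sharing a clause are at distance one. Put $\varepsilon_k=2^{-k/2}$.

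**Lemma 8.** On $\mathbb T$, BP started from $1/2$ converges almost surely to messages $p\in(0,1)$ satisfying (1). Their law $\nu$ is symmetric about $1/2$, and $L=\operatorname{logit}p$ satisfies $\mathbb Ee^{2L}\le1+\varepsilon_k$. Consequently
$$\mathbb EL^2\le\varepsilon_k,\quad\mathbb Ep^2\le0.26,\quad\mathbb E(1-p)^{-2}\le5,\quad\mathbb E\frac1{p(1-p)}\le4+\varepsilon_k.\tag{13}$$

*Proof.* For symmetric $L$, the bound $\mathbb Ee^{2L}\le1+\varepsilon_k$ implies (13). If the inputs satisfy this bound, then
$$\ln\mathbb Ee^{2L_{\rm out}}=\tfrac d2\mathbb E\big[(1-X)^2+(1-X)^{-2}-2\big]\le2d\,\mathbb E\frac{X^2}{(1-X)^2}\le2d\,(0.26)^{k-2}\,\mathbb Ee^{2L}.$$
The right side is below $\ln(1+\varepsilon_k)$, so all iterates satisfy the bound.

By (12), the value of $\mathbb E\Delta^2$ between consecutive iterates decays geometrically. Hence the logits converge almost surely to finite limits. Fatou's lemma finishes the proof. ∎

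**Proof of Theorem 2(b).** Consider $\mathbb E\Delta^2$ between the true marginal of $x_n$ and its $\omega$-round BP estimate. Let $e_\omega$ be the supremum of its $\limsup$ over admissible sequences with $j=0$.

Use the cavity decomposition. By Proposition 6 and (6), the true marginal is given by (1) applied to the true marginals in $F'$, up to $o_P(1)$ in $\Delta$. W.h.p. the $(\omega+1)$-round estimate is (1) applied to the $\omega$-round estimates in $F'$.

Both empirical second moments in $F'$ are at most $q_0$ w.h.p. For the true marginals this follows from Lemma 4. For the BP estimates it follows from local convergence and the proof of Lemma 8. Conditioning on $(F',D)$ and applying (12) gives $e_{\omega+1}\le e_\omega/2$. So $e_\omega\to0$. Local convergence and Lemma 8 then give the empirical law. ∎

**The local limit of $(\Phi,\sigma)$.** Define the *broadcast measure* on the solutions of $\mathbb T$ as follows. Its restriction to depth $\omega$ weights each satisfying assignment by the product, over the variables at depth $\omega$, of the probabilities that their messages $p$ give to their values. By (1), these restrictions are consistent.

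Expose the depth-$\omega$ neighbourhood of $x_n$ in $\Phi$, and delete its clauses and interior variables. What remains is admissible. By Theorem 2(a,b), in this remainder the boundary variables are asymptotically independent, with i.i.d. marginals of law $\nu$. Restoring the deleted clauses shows that
$$(\Phi,\sigma)\text{ converges locally to }\mathbb T\text{ with the broadcast measure.}\tag{14}$$
By exchangeability, in the limit each non-root variable is assigned at time $t$ independently with probability $1-\theta$.

**Proof of Theorem 2(c).** Let $\Phi^i$ consist of the first $i$ clauses $c_1,\dots,c_i$. Put $Y_i=Y(\Phi^i,c_{i+1})$, using the threshold $z(n,i)$. Apply Lemma 3 on a fine grid of densities and use monotonicity. W.h.p. $Z(\Phi^{i+1})\ge z(n,i)$ for all $i<m$, and then $\ln Z(\Phi)=n\ln2-\sum_iY_i$.

If $i/n\to r'$, parts (a) and (b) show that $\mathbb E[\min(Y_i,K)\mid\Phi^i]$ converges in probability to a constant depending on $r'$ and $K$. The corresponding martingale differences sum to $o_P(n)$. By Lemma 5, truncation at $K$ costs $O(K^{1-\gamma}n)$ in expectation. Hence $n^{-1}\ln Z(\Phi)$ converges in probability to a constant. That constant equals $\lim G(n,m_n)/n$, where $m_n=\lceil rn\rceil$ and
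$$G(n,m)=\mathbb E\ln\max\{Z(F(n,m,0)),z(n,m)\}.$$

For $m/n\to r$ we have
$$G(n,m+1)-G(n,m)\to b_1:=\mathbb E\ln(1-p_1\cdots p_k),$$
$$G(n,m)-\mathbb E\,G(n-1,m-D)\to b_2:=\mathbb E\ln(\bar A_++\bar A_-).$$
Indeed, the underlying random differences converge in law by (a), (b) and Lemma 3. They are uniformly integrable by Lemma 5 and the bound on the right side of (8), since $\ln z(n,m)$ is linear in $(n,m)$. Therefore
$$G(n,m_n)-G(n-1,m_{n-1})=b_2+(m_n-m_{n-1}-d)b_1+o(1).$$
Summing over $n$ gives the limit $b_2+(r-d)b_1=\mathfrak B$. ∎

## 5. Fixed points on the tree

Write $T=T_\theta$. Given the priors, $A_\pm$ has mean $\bar A_\pm$, so $T$ maps channels to channels. The set of channels is weakly compact. The map $T$ is continuous: along a convergent sequence of channels the weights $W$ converge in law with constant mean one, so they are uniformly integrable.

Write $\pi\preceq\pi'$ if there is a coupling $(p,\eta,\eta')$ with $\mathbb E[\eta'\mid p,\eta]=\eta$. This relation is closed under weak limits. Put
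$$B(\pi)=\mathbb E\sqrt{\frac{\eta(1-\eta)}{p(1-p)}}\in[0,1],\qquad U(\pi)=\pi(0<\eta<1).$$
By Jensen's inequality, $\alpha$, $H$ and $B$ are strictly decreasing with respect to $\preceq$.

The iterates of $T$ have the following meaning. Sample the broadcast measure, and reveal each non-root variable with probability $1-\theta$. At each variable of depth $\omega$, also observe a conditionally independent signal whose prior–posterior pair, within that variable's own subtree, has law $\pi$. Given $\mathbb T$ and these observations, the prior–posterior pair at the root has law $T^\omega\pi$. This follows by induction. Attaching the root's clauses reweights the product law of the observations in the subtrees by $W$, and Bayes' rule gives (1).

For $\pi=\pi^\varnothing$, the posteriors form a martingale in $\omega$. For $\pi=\pi^{\rm full}$, they form a reverse martingale, by the Markov property. So $\pi^\pm_\theta$ exist and are fixed points of $T$. Comparing the information available gives
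$$\pi_\theta^-\preceq\pi\preceq\pi_\theta^+\ \text{ for every fixed point }\pi,\qquad\pi^\pm_{\theta'}\preceq\pi_\theta^\pm\ \text{ for }\theta<\theta'.\tag{15}$$

For one clause with inputs from $\hat\pi$, put $w=(1-X)/(1-\bar X)$ and $\beta(\pi)=\mathbb E\sqrt w$. Then $\mathbb Ew=1$. By symmetry, each input $\eta$ has second moment
$$q=\tfrac12(1-\theta\alpha(\pi)).$$

**Lemma 9.** Let $\pi$ be a channel and $\alpha=\alpha(\pi)$.

(a) $B(T\pi)=e^{-d(1-\beta(\pi))}\le2\exp\big(-\frac\rho4(1-\theta\alpha)^{k-1}\big)$.

(b) $1-2\alpha(T\pi)-\varepsilon_k\le d\,\mathbb E(1-w)^2\le20\rho(1-\theta\alpha)^{k-2}$.

(c) $U(T\pi)\le2\exp(-\rho(1-\lambda U(\pi)))$.

(d) $\alpha(T\pi^{\rm full})\ge e^{-\rho}/4$.

(e) If $\pi\preceq\pi'$ are fixed points and $4\rho\lambda B(\pi)(1-\theta\alpha(\pi'))^{k-2}<1$, then $\pi=\pi'$.

*Proof.* (a) The weight $W$ cancels the normalisations in (1). Hence $B(T\pi)=\mathbb E\prod_i\sqrt{w_i}=e^{-d(1-\beta)}$. Moreover,
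$$1-\beta=\tfrac12\mathbb E(1-\sqrt w)^2\ge\tfrac18\mathbb E(X-\bar X)^2\ge\tfrac18\big(q^{k-1}-0.26^{k-1}\big).$$
Now use $dq^{k-1}=2\rho(1-\theta\alpha)^{k-1}$.

(b) Given the priors, $X$ has mean $\bar X\le p_1$. By (13),
$$\mathbb E(1-w)^2\le\mathbb E\frac{X^2}{(1-p_1)^2}\le5q^{k-2}.$$
This is the second inequality. Cauchy–Schwarz and (13) give $2\alpha\ge B^2-\varepsilon_k$ for every channel. Finally, $1-B(T\pi)^2\le2d(1-\beta)\le d\,\mathbb E(1-w)^2$.

(c) Use $W\le A_+/\bar A_++A_-/\bar A_-$ and the independence of the clauses of the two signs. This gives
$$U(T\pi)\le2\,\mathbb P(A_->0)=2\exp\big(-\tfrac d2\mathbb P(X=1)\big)=2\exp\big(-\rho(1-\theta U(\pi))^{k-1}\big).$$
Bernoulli's inequality finishes the proof.

(d) Here $A_\pm\in\{0,1\}$. By Jensen's inequality,
$$\alpha(T\pi^{\rm full})=\mathbb E\frac{\bar A_+\bar A_-}{\bar A_++\bar A_-}\ge\frac1{2\,\mathbb E\bar A_+^{-1}}.$$
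By (13), $\mathbb E\bar A_+^{-1}=\exp\big(\rho+\frac d2\mathbb E\frac{\bar X^2}{1-\bar X}\big)\le2e^\rho$.

(e) For $y,\bar y\in[0,1]$, consider the function
$$\eta\mapsto y^2\sqrt{\frac{\eta(1-\eta)}{p(1-p)}}-\sqrt{\frac{1-y\eta}{1-\bar yp}}.$$
Its second derivative is
$$\frac{y^2}4\Big[(1-y\eta)^{-3/2}(1-\bar yp)^{-1/2}-(\eta(1-\eta))^{-3/2}(p(1-p))^{-1/2}\Big]\le0,$$
so it is concave.

Replace the $k-1$ inputs from $\hat\pi$ by inputs from $\hat\pi'$ one at a time. Let $y,\bar y$ be the products of the other posteriors and priors. By Jensen's inequality, each replacement lowers $\mathbb E\sqrt w$ by at most $\theta\,\mathbb Ey^2\,(B(\pi)-B(\pi'))$. Also $\mathbb Ey^2\le((1-\theta\alpha(\pi'))/2)^{k-2}$. By (a),
$$B(\pi)-B(\pi')\le B(\pi)\,d\,(\beta(\pi)-\beta(\pi'))\le4\rho\lambda B(\pi)(1-\theta\alpha(\pi'))^{k-2}\,(B(\pi)-B(\pi')).$$
So $B(\pi)=B(\pi')$, and hence $\pi=\pi'$. ∎

**Lemma 10.** Let $\rho\ge\rho_0$ and $\lambda_0=2\ln\rho+4\ln\ln\rho$.

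(i) If $\lambda\ge\lambda_0$, then $\alpha(T^\omega\pi^\varnothing)\ge0.4$ for all $\omega$, and $1-2\alpha(\pi_\theta^-)\le\varepsilon_k+20\rho e^{-\lambda/3}$.

(ii) If $\lambda\le e^{\rho-2}/\rho$, then $U(\pi_\theta^+)\le2e^{1-\rho}$.

(iii) If $\lambda\ge\rho/2$, then any fixed point with $\alpha\ge1/20$ equals $\pi^-_\theta$.

(iv) If $\lambda\le3\rho$, then any fixed point with $\lambda\alpha\le1$ equals $\pi_\theta^+$.

(v) If $\lambda\le2\ln\rho-2\ln\ln\rho$ or $\lambda\ge10\rho e^\rho$, then $\pi_\theta^-=\pi_\theta^+$.

If instead $\rho\le\rho_1$, then $\alpha(T^\omega\pi^\varnothing)\ge0.4$ and $\pi_\theta^-=\pi_\theta^+$ for all $\omega$ and $\theta$.

*Proof.* (i) Put $R=1-2\alpha$. Initially $R\le\varepsilon_k$. If $R\le1/\ln\rho$, then by Lemma 9(b) the next value of $R$ is at most
$$\varepsilon_k+O(\rho e^{-\lambda_0/2})=\varepsilon_k+O(\ln^{-2}\rho)\le1/\ln\rho.$$
So $\alpha\ge0.4$ throughout. One more application of Lemma 9(b) gives the second claim.

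(ii) By Lemma 9(c), $T$ preserves the bound $U\le2e^{1-\rho}$. This bound holds for $\pi^{\rm full}$ and passes to weak limits.

(iii) Apply Lemma 9(e) to $\pi^-_\theta\preceq\pi$. The coefficient is at most $4\rho\lambda e^{-\lambda/25}<1$.

(iv) By Lemma 9(a), $B(\pi)\le2e^{-\rho/(4e)}$. Apply Lemma 9(e) to $\pi\preceq\pi^+_\theta$.

(v) In the first case, $(1-\theta/2)^{k-1}\ge\frac12e^{-\lambda/2}\ge\ln\rho/(2\rho)$. By Lemma 9(a), $\alpha(\pi^-_\theta)\le B(\pi_\theta^-)/2\le\rho^{-1/8}$, so (iv) applies. In the second case, $\alpha(\pi^+_\theta)\ge e^{-\rho}/4$ by Lemma 9(d). The coefficient in Lemma 9(e) is then at most $4\rho\lambda\exp(-\lambda e^{-\rho}/5)<1$.

For $\rho\le\rho_1$, Lemma 9(b) gives $\alpha(T\pi)\ge0.4$ for every $\pi$. The coefficient in Lemma 9(e) is then at most $4\rho\lambda e^{-\lambda/3}<1$. ∎

BP starts from $1/2$ rather than from the priors $p$, so its output is not a posterior. The next lemma shows that this difference dies out.

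**Lemma 11.** Suppose that $\rho\ge\rho_0$ and $\lambda\ge\rho/2$, or that $\rho\le\rho_1$. On the tree, let $\eta_\omega$ be the root posterior corresponding to $T^\omega\pi^\varnothing$. Let $\eta'_\omega$ be computed in the same way, but with input $1/2$ at the unrevealed variables of depth $\omega$. Then $\mathbb E\Delta(\eta_\omega,\eta_\omega')^2\to0$.

*Proof.* Call this expectation $e_\omega$. By (13), $e_0\le1/400$. Suppose $e_\omega\le1/400$. Then
$$2\mathbb E\eta'_\omega(1-\eta_\omega')\ge0.4-2\sqrt{e_\omega}\ge0.3.$$
So at the next step, both kinds of inputs have second moment at most $q=(1-0.3\theta)/2$, revealed inputs included.

Consider one clause, and let $I_j$ indicate that its $j$th input is unrevealed. By (11),
$$\delta^2\le4\sum_{i,j}I_iI_jy_j^2\Delta(\eta_j,\eta_j')^2.$$
In each term, use $1/(1-\bar X)\le1/(1-p_s)$ for some $s\notin\{i,j\}$, and drop the factors with indices $i,s$ from $y_j$. By independence,
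$$Q:=d\,\mathbb E\frac{\delta^2}{1-\bar X}\le12d(\lambda+\lambda^2)q^{k-4}e_\omega\le192\rho(\lambda+\lambda^2)e^{-\lambda/4}e_\omega .$$

The triples $(p,\eta,\eta')$ obey the recursion with weight $W\le A_+/\bar A_++A_-/\bar A_-$. By symmetry, $e_{\omega+1}$ is at most twice the expectation of $\Delta^2$ under the weight $A_+/\bar A_+=\prod_{i:\epsilon_i=+}w_i$. Under this weight the clauses still form a Poisson process, and the intensity of the positive clauses is multiplied by $w$.

Both $w$ and $1$ are at most $1/(1-\bar X)$. Hence the variance of $\sum\epsilon_i\delta_i$ and the mean of $\sum\delta_i^2$ are each at most $Q$. The squared mean of $\sum\epsilon_i\delta_i$ is
$$\big(\tfrac d2\mathbb E[(w-1)\delta]\big)^2\le\tfrac14\,d\,\mathbb E(w-1)^2\cdot Q\le Q,$$
by Lemma 9(b). So (11) gives $e_{\omega+1}\le6Q\le e_\omega/2$. ∎

## 6. The decimated formula follows a fixed point

For a model $F$, put $\xi_t(F)=\sum_{L\ge1}2^{-L}(S_t-S_{t+L})$. Call $t$ *good* if
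$$\xi_t(\Phi)+\sum_{K=0}^m2^{-K}\xi_t(F(n-1,m-K,0))\le n^{-1/2}.$$
By (9), all but $6\sqrt n$ times are good. Along good times, in $\Phi$ and in each $F(n-1,m-K,0)$ with $K$ fixed, any fixed number of variables are asymptotically independent given the first $t$ values.

**Proposition 12.** Let $\rho\ge\rho_0$ and let $t$ be good. Every subsequential limit in law $\Pi$ of $\pi_{n,t}$ almost surely satisfies one of the following:

* $\Pi=\pi^+_\theta$, $\lambda<3\rho$ and $\alpha(\Pi)\le e^{1-\rho}$;
* $\Pi=\pi_\theta^-$, $\lambda>\rho/2$ and $\alpha(\Pi)\ge0.4$.

For $\theta$ close enough to $1$, only the second case occurs.

*Proof.* Let $F_K=F(n-1,m-K,0)$, and let $\pi_K$ be its analogue of $\pi_{n,t}$. Pass to a further subsequence along which every $\pi_K$ converges in law, say to $\Pi_K$.

*The limits are channels.* Write $p_l$ for the prior of a literal $l$. By Theorem 2(b) and exchangeability, the priors have limiting empirical law $\nu$ on the literals of any deterministic set of $\Omega(n)$ variables.

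Let $f$ be continuous. By Proposition 6, the average of $f(p_l)(\mathbf 1\{l\text{ false}\}-p_l)$ over such a set tends to $0$ in $L^2$. Apply this to the unassigned variables and condition on the first $t$ values. It follows that $\Pi$ and $\Pi_K$ are almost surely channels. Applying it to the assigned variables shows that the empirical law of the pairs over *all* literals of $F_K$ tends, jointly with $\pi_K$, to $\hat\Pi_K$.

*The cavity step.* Fix $j\le K$, and condition on $x_n$ having degree $j$. Then $\Phi$ is obtained from $F_K$ by adding $j$ random clauses containing $x_n$ and $K-j$ random clauses not containing it. For an assignment of $x_1,\dots,x_{n-1}$, let $N\in\{0,1,2\}$ count the values of $x_n$ that satisfy the new clauses.

Let $\mathbb Q$ be the law under which $u=(\sigma_1,\dots,\sigma_t)$ is drawn from $\mu_{F_K}$, independently of the new clauses. When $\Phi$ is satisfiable, the true law of $u$ has density
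$$W_n=\frac{\mu_{F_K}(N\mid u)}{\mu_{F_K}(N)}$$
with respect to $\mathbb Q$.

Under $\mathbb Q$, the prior–posterior pairs of the new literals converge to conditionally i.i.d. samples from $\hat\Pi_K$. By Proposition 6 and the goodness of $t$, both expectations in $W_n$ can be computed, up to $o_P(1)$, as if these literals were independent. The limiting denominator is positive. So $W_n$ converges in law, jointly with these data, to
$$W\cdot w_1\cdots w_{K-j}.$$
Here $W$ is the weight defining $T$ for degree $j$, and the $w_i$ belong to the other new clauses. Given $\Pi_K$, these factors are independent with mean one. As $\mathbb E_{\mathbb Q}W_n\le1$, the $W_n$ are uniformly integrable.

A further random unassigned variable is asymptotically independent of the new literals, under both $\mu_{F_K}$ and $\mu_{F_K}(\cdot\mid u)$. So on $\{W_n>\varepsilon\}$, adding the new clauses changes its prior and its posterior by $o_P(1)$. On that event $\pi_{n,t}$ and $\pi_K$ are therefore asymptotically equal, and the pair at $x_n$ is asymptotically given by (1). The event $\{W_n\le\varepsilon\}$ has true probability at most $\varepsilon+o(1)$.

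Let $T^{(j)}$ be $T$ conditioned on $D=j$. For continuous $f$ and $g$, we have shown that
$$\mathbb E\big[f(\pi_{n,t})\,g(p_{x_n},\eta_{x_n})\mid D=j\big]\to\mathbb E\big[f(\Pi_K)\,(T^{(j)}\Pi_K)(g)\big].$$
Sum over $j\le K$ and use exchangeability. This gives
$$\big|\mathbb E[f(\Pi)\Pi(g)]-\mathbb E[f(\Pi_K)(T\Pi_K)(g)]\big|\le2\|f\|_\infty\|g\|_\infty\,\mathbb P(\mathrm{Po}(d)>K).$$

Taking $g=1$ shows that $\Pi_K\to\Pi$ in law as $K\to\infty$. Since $T$ is continuous, $\mathbb E[f(\Pi)(\Pi(g)-T\Pi(g))]=0$ for all $f,g$. Choose $f$ to be a continuous extension of $\pi\mapsto\pi(g)-T\pi(g)$. It follows that $T\Pi=\Pi$ almost surely.

*Identification.* Since $t$ is good, the relative distance $a$ in Lemma 4 equals $\alpha(\pi_{n,t})+o_P(1)$, by Chebyshev's inequality. So $\alpha(\Pi)$ satisfies (near) or (far). Lemma 10(i)–(iv) finishes the proof. ∎

## 7. Proof of Theorem 1

Assume $\rho\ge\rho_0$ until the last paragraph. Abbreviate $H^\pm(\theta)=H(\pi_\theta^\pm)$ and $\alpha^\pm(\theta)=\alpha(\pi_\theta^\pm)$.

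**Step 1: condensation is irreversible.** Let $t$ be good, and let $t'>t$ with $n-t'=\Omega(n)$. Asymptotic conditional independence and exchangeability give
$$\frac1{n-t'}\sum_{v>t'}(\sigma_v-M_t(v))^2=\tfrac12\alpha(\pi_{n,t})+o_P(1).$$
Given $\mathcal F_{t'}$, the left side has expectation at least $\frac12\alpha(\pi_{n,t'})$. Hence
$$\alpha(\pi_{n,t'})\le\alpha(\pi_{n,t})+o_P(1).\tag{16}$$

Call a time $t$ *condensed* if $\alpha(\pi_{n,t})\le0.1$. By (16) and Proposition 12, the probability that $t$ is condensed and $t'$ is not tends to zero.

**Step 2: the area identity.** We have
$$\ln Z(\Phi_t)=-\sum_{s=t}^{n-1}\ln\mu_\Phi(\sigma_{s+1}\mid\sigma_1,\dots,\sigma_s).$$
Revealing the variables in uniformly random order does not change the law of $(Z(\Phi_s),\pi_{n,s})_s$. With that order, the $s$th term contributes conditional mean $H(\pi_{n,s})$ given the past, and it has bounded second moment. Hence
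$$\ln Z(\Phi_t)=\sum_{s\ge t}H(\pi_{n,s})+o_P(n).$$

Let $I_n(\theta)$ indicate that the good time nearest to $(1-\theta)n$ is condensed. Put $\Gamma=H^--H^+\ge0$. Proposition 12 and dominated convergence give
$$\frac1n\ln Z(\Phi_t)=\int_0^\theta\big(H^-(s)-I_n(s)\Gamma(s)\big)\,ds+o_P(1).\tag{17}$$
At $t=0$, Theorem 2(c) yields
$$\int_0^1I_n\Gamma\ \longrightarrow\ \int_0^1H^--\mathfrak B\qquad\text{in probability.}\tag{18}$$

**Step 3: the threshold.** By Proposition 12, $I_n(\theta)\to1$ for $\lambda\le\rho/2$. Also $I_n(\theta)\to0$ for $\lambda\ge3\rho$ and for $\theta$ near $1$. By Lemma 10(i,ii), $\Gamma>0$ whenever $\lambda_0\le\lambda\le e^{\rho-2}/\rho$.

So the limit in (18) equals $\int_0^{\theta_c}\Gamma$ for a unique $\theta_c$. It satisfies $\rho/2\le k\theta_c\le3\rho$ and $\theta_c<1$. This is equation (2).

Let $t$ be good, with $\theta>\theta_c$. On the event that $t$ is condensed, Step 1 gives $\int_0^1I_n\Gamma\ge\int_0^\theta\Gamma-o_P(1)$. By (18), this event has probability $o(1)$.

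Now let $\theta<\theta_c$. On the event that $t$ is not condensed, Step 1 gives $\int_0^1I_n\Gamma\le\int_0^\theta\Gamma+o_P(1)$. So this event also has probability $o(1)$.

Thus $\pi_{n,t}\to\pi_\theta$ along good times when $\theta\neq\theta_c$, and (17) proves (a).

**Step 4: proof of (b).** For arbitrary $t$ with $\theta\ne\theta_c$, choose good times $t_0\le t\le t_1$ within $O(\sqrt n)$ of $t$. If there is no such $t_0$, then $\theta=1$ and we take $t_0=0$, for which $\pi_{n,0}\to\pi^\varnothing=\pi_1^-$. Since $M_s$ is a martingale,
$$\mathbb E(M_t-M_{t_0})^2\le\mathbb E(M_{t_1}-M_{t_0})^2=\tfrac12\mathbb E\big[\alpha(\pi_{n,t_0})-\alpha(\pi_{n,t_1})\big]\to0 .$$
So $\pi_{n,t}\to\pi_\theta$ for every sequence $t$.

In particular, $S_t-S_{t+2}=\mathbb E[H(\pi_{n,t})-H(\pi_{n,t+2})]\to0$. By (9) and Chebyshev's inequality, the relative distance converges to $\alpha(\pi_\theta)$. The stated bounds on $\pi_\theta$ follow from Lemma 10(i,ii).

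It remains to prove the claim about balls. Let $\theta>\theta_c$ and $c=(\theta-\theta_c)/4$. Call a solution of $\Phi_t$ *heavy* if its ball of radius $\theta n/50$ has mass above $e^{-cn}$. A maximal disjoint family of such balls has at most $e^{cn}$ members. Every heavy solution is within distance $\theta n/25$ of one of their centres.

Let $J$ be the set of variables assigned between times $t$ and $\lfloor(1-\theta_c)n\rfloor$. We may take $J$ to be uniformly random. If $\sigma$ is heavy, then w.h.p. $\sigma_J$ is within distance $|J|/20$ of the restriction of a centre. There are at most $e^{cn+0.2|J|}$ such patterns.

Since $h(\eta)\ge4\ln2\cdot\eta(1-\eta)$, we have $H^-\ge2\ln2\cdot\alpha^->0.55$ on $[\theta_c,1]$. By (a), w.h.p. the pattern $\sigma_J$ has conditional probability at most $e^{-|J|/2}$. Hence $\mathbb P(\sigma\text{ heavy})\le o(1)+e^{cn-0.3|J|}\to0$.

**Step 5: the other thresholds.** Define
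$$\theta_{\rm loc}=\sup\{\theta\le\theta_c:\pi_\theta^-=\pi_\theta^+\},\qquad\theta_{\rm rec}=\inf\{\theta\ge\theta_c:\pi_\theta^-=\pi_\theta^+\},$$
with $\theta_{\rm rec}=1$ if the second set is empty.

Suppose the two fixed points agree at some $\theta'\le\theta_c$. For $\theta<\theta'$, (15) gives $\alpha^-(\theta)\le\alpha^+(\theta')\le e^{1-\rho}$. By Lemma 10(iv), they agree at $\theta$.

Suppose they agree at some $\theta'\ge\theta_c$. For $\theta>\theta'$, (15) gives $\alpha^+(\theta)\ge\alpha^-(\theta')\ge0.4$. By Lemma 10(iii), they agree at $\theta$.

So the fixed points coincide outside $[\theta_{\rm loc},\theta_{\rm rec}]$, and $\alpha^->\alpha^+$ in the interior of this interval. Lemma 10(i,ii,v) gives the bounds on $\theta_{\rm loc}$ and $\theta_{\rm rec}$ in (e). These bounds imply $0<\theta_{\rm loc}<\theta_c<\theta_{\rm rec}$.

**Step 6: proof of (c) and (d).** For any $\mathcal F_t$-measurable estimate $\hat M$,
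$$\mathbb E(M_t-\hat M)^2=\mathbb E(\sigma_n-\hat M)^2-\mathbb E(\sigma_n-M_t)^2.\tag{19}$$
By (b), the last term tends to $\frac12\alpha(\pi_\theta)$. If $\hat M\in[0,1]$ depends on a bounded neighbourhood, then by (14) the first term on the right can be evaluated on the tree. There it is at least $\frac12\alpha^-(\theta)$. This proves the lower bound in (c).

For $\theta>\theta_c$ and $\hat M=\mathrm{BP}_\omega$, Lemma 11 shows that the tree error tends to $\frac12\alpha^-(\theta)$ as $\omega\to\infty$. This proves (3).

Now start BP from the messages after $\omega'$ rounds on the undecimated formula. By Lemma 8, as $\omega'\to\infty$ its output on the tree tends to the posterior $\eta_\omega$. The error of $\eta_\omega$ tends to $\frac12\alpha^-(\theta)$, which equals $\frac12\alpha(\pi_\theta)$ for $\theta<\theta_{\rm loc}$. This completes (c).

The marginal $M_t^\omega$ is a function of the depth-$\omega$ neighbourhood in $(\Phi,\sigma)$, with the assigned variables marked. Hence
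$$\mathbb E(M_t^\omega-M_t)^2=\mathbb E(\sigma_n-M_t)^2-\mathbb E(\sigma_n-M_t^\omega)^2\to\tfrac12\big(\alpha(\pi_\theta)-\alpha(T^\omega\pi^{\rm full})\big).$$
Letting $\omega\to\infty$ and using Step 5 proves (d).

**Step 7: the location of $\theta_c$.** The counting bound and Markov's inequality give $\phi-\kappa\le\mathfrak B\le\phi$. So $k(\ln2-\mathfrak B)=\rho+O(k\rho2^{-k})$. Equation (2) becomes
$$k\theta_c\ln2=\rho+O(k\rho2^{-k})+k\int_0^{\theta_c}H^+-k\int_{\theta_c}^1(\ln2-H^-).$$
By Lemma 10(ii), the first integral term is $O(\rho e^{-\rho})$. We have $0\le\ln2-H^-\le1-2\alpha^-$. So by Lemma 10(i), the second integral term is at most $k\varepsilon_k+60\rho e^{-\rho/6}$. All the errors are $O(e^{-\rho/7})$, which completes (e).

**Small densities.** Let $\rho\le\rho_1$. By (14),
$$\liminf_n\mathbb E(\sigma_n-M_t)^2\ge\lim_\omega\lim_n\mathbb E(\sigma_n-M_t^\omega)^2=\tfrac12\alpha^+(\theta).$$
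By Lemmas 10 and 11, the tree error of $\mathrm{BP}_\omega$ tends to $\frac12\alpha^-(\theta)=\frac12\alpha^+(\theta)$. So (19) gives (3). ∎

## References

[AC] D. Achlioptas, A. Coja-Oghlan. Algorithmic barriers from phase transitions. FOCS 2008.

[ACGP] E. Abbe, E. Cornacchia, Y. Gu, Y. Polyanskiy. Stochastic block model entropy and broadcasting on trees with survey. arXiv:2101.12601.

[ACR] D. Achlioptas, A. Coja-Oghlan, F. Ricci-Tersenghi. On the solution-space geometry of random constraint satisfaction problems. *Random Structures Algorithms* 38 (2011).

[AP] D. Achlioptas, Y. Peres. The threshold for random $k$-SAT is $2^k\log2-O(k)$. *J. Amer. Math. Soc.* 17 (2004).

[ASS] M. Aizenman, R. Sims, S. Starr. Extended variational principle for the Sherrington–Kirkpatrick spin-glass model. *Phys. Rev. B* 68 (2003).

[C] A. Coja-Oghlan. On belief propagation guided decimation for random $k$-SAT. arXiv:1007.1328.

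[CCG+] A. Chatterjee, A. Coja-Oghlan, C. Greenhill, V. Pfenninger, M. Rolvien, P. Zakharov, K. Zampetakis. The random $k$-SAT Gibbs uniqueness threshold revisited. arXiv:2506.01359.

[CCK+] A. Chatterjee, A. Coja-Oghlan, M. Kang, L. Krieg, M. Rolvien, G. Sorkin. Belief Propagation guided decimation on random $k$-XORSAT. arXiv:2501.17657.

[CLW+] Z. Chen, A. Lonkar, C. Wang, K. Yang, Y. Yin. Counting random $k$-SAT near the satisfiability threshold. arXiv:2411.02980.

[CMR] A. Coja-Oghlan, N. Müller, J. Ravelomanana. Belief Propagation on the random $k$-SAT model. arXiv:2011.02303.

[CP] A. Coja-Oghlan, A. Pachon-Pinzon. The decimation process in random $k$-SAT. *SIAM J. Discrete Math.* 26 (2012); arXiv:1102.3145.

[F] E. Friedgut. Sharp thresholds of graph properties, and the $k$-SAT problem. *J. Amer. Math. Soc.* 12 (1999).

[M] A. Montanari. Estimating random variables from random sparse observations. *Eur. Trans. Telecommun.* 19 (2008).

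[MMRU] C. Méasson, A. Montanari, T. Richardson, R. Urbanke. The generalized area theorem and some of its consequences. arXiv:cs/0511039.

[MRS] A. Montanari, F. Ricci-Tersenghi, G. Semerjian. Solving constraint satisfaction problems through belief propagation-guided decimation. Allerton 2007.

[MZ] R. Monasson, R. Zecchina. Entropy of the $K$-satisfiability problem. *Phys. Rev. Lett.* 76 (1996).

[P] D. Panchenko. The Mézard–Parisi formula. arXiv:2610.39545.

[RS] F. Ricci-Tersenghi, G. Semerjian. On the cavity method for decimated random constraint satisfaction problems and the analysis of belief propagation guided decimation algorithms. *J. Stat. Mech.* (2009); arXiv:0904.3395.

[RT] P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.

[T] M. Talagrand. The high temperature case for the random $K$-sat problem. *Probab. Theory Related Fields* 119 (2001).

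[WYYZ] C. Wang, Y. Yin, Y. Yu, Y. Zhang. Single-variable connectivity in random $k$-SAT. arXiv:2611.05981.
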